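\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vac}{{|0\rangle}}
\newcommand{\hf}{\frac12}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Specm}{Specm}
\DeclareMathOperator{\Fer}{Fer}
\DeclareMathOperator{\SF}{SF}
\def\le{\leqslant}
\def\ge{\geqslant}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
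\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\title[Local models and finite generation]{Local models and finite generation of the vertex algebras of gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce local models of a vertex algebra, which can be viewed as quantized tangent cones at points of its associated variety, and prove that a self-dual vertex algebra with one noetherian local model is finitely strongly generated.
As an application we show that the vertex algebra of every four-dimensional $\mathcal{N}=2$ superconformal gauge theory with full hypermultiplets is finitely strongly generated, and that its associated variety has an irreducible component in common with the Higgs branch.
We also prove finite strong generation, and the vanishing of the BRST cohomology in nonzero degrees, for every completely Higgsable gauge theory in three or four dimensions.
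\end{abstract}

\maketitle

\section{Introduction}

A vertex algebra $V$ determines a Poisson algebra $R_V$, whose spectrum is the associated variety $X_V$ \cite{Ara12}.
To study $V$ through the geometry of $X_V$ and of its arc space, one needs $R_V$ to be finitely generated, that is, $V$ to be {\em finitely strongly generated}.
This is a standing hypothesis in the work of Arakawa and Moreau \cite{AM} on the singular support of quasi-lisse vertex algebras, and it is part of the notion of a quasi-lisse vertex algebra \cite{AK}.

As recalled in \cite{AM}, the vertex algebras attached to four-dimensional $\mathcal N=2$ superconformal field theories \cite{BLL} are expected to be quasi-lisse, and so are the boundary vertex algebras of three-dimensional gauge theories \cite{CG,CCG}.
In four dimensions the prediction of Beem and Rastelli \cite{BR} is that $V$ is finitely strongly generated and that $X_V$ is the Higgs branch.
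For a gauge theory, $V$ is the relative BRST cohomology of a free field algebra.
This definition provides no generators, and even the finiteness has been established only for particular families; see \cite{AKMo} for Hilbert schemes of points, and the recent paper \cite{ADS} for families coming from classical invariant theory.
The finiteness theorems for orbifolds \cite{Lin,Rie} do not apply, because a cohomology is only a subquotient.
Nor can one expect to argue from the classical limit: already the invariants of $\{\pm1\}$ on the arc space of $\C^2$ are not finitely generated as a differential algebra.

In this paper we introduce the notion of a {\em local model} of a vertex algebra.
It is the graded algebra of a filtration which measures the order of vanishing at a point of $X_V$.
We prove that a self-dual conical vertex algebra is finitely strongly generated as soon as {\em one} of its local models is noetherian (Theorem~\ref{Th:criterion}).
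Thus a global finiteness property can be tested at a generic point, where the singularities of $X_V$ are invisible.

This criterion has two applications to gauge theories.

First, let $G$ be a reductive group and $N$ a representation whose trace form is the Killing form.
These are the data of a four-dimensional $\mathcal N=2$ superconformal gauge theory with full hypermultiplets.
They include conformal SQCD, the conformal quiver theories with special unitary gauge groups, and $\mathcal N=4$ Yang--Mills theory.
We show that the vertex algebra of {\em every} such theory is finitely strongly generated (Theorem~\ref{Th:4d}).
We also show that an irreducible component of the Higgs branch is an irreducible component of the associated variety (Theorem~\ref{Th:component}).

Second, we allow an arbitrary symplectic representation $M$, together with free fermions which cancel the anomaly, as in three dimensions.
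Suppose that the theory is {\em completely Higgsable}, that is, the zero fiber of the moment map contains a closed orbit with finite stabilizer.
Then its vertex algebra is finitely strongly generated, and the BRST cohomology vanishes in all nonzero degrees (Corollary~\ref{Co:higgsable}).
No flatness of the moment map is assumed.

We do not prove the whole of the Beem--Rastelli conjecture.
For full hypermultiplets, our results reduce it to the irreducibility of $X_V$, which we leave open.
Theories with half-hypermultiplets are covered only under the hypothesis of Theorem~\ref{Th:main}.

Several ingredients come from earlier work.
The idea of regarding linear forms on $R_V$ as vectors in a $V$-module is due to Li \cite{Li99}.
That the vertex algebra should become free at a generic point of the Higgs branch is the principle behind \cite{BMR}; see also \cite{AKM}.
To pass from classical to quantum cocycles we use the Hodge theory of Beem and Garner \cite{BG}, which extends that of \cite{FGZ}.
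We prove the identity that we need in Section~\ref{sec:hodge}.

\subsection*{Notations}
The ground field is $\C$. Vertex algebras may have an odd part, and reductive groups may be disconnected.
For a representation $P$ of a Lie algebra, $\tr_P$ is the bilinear form $(\xi,\eta)\mapsto\tr_P(\xi\eta)$. In particular $\tr_\g$ is the Killing form of $\g$.

\section{Self-dual vertex algebras}\label{sec:selfdual}

Let $V$ be a vertex algebra.
By a {\em $V$-module} we mean a weak module: no grading is required, but $a_{(n)}v=0$ for given $a$, $v$ and large $n$.
We say that $V$ is {\em conical} if it has a conformal vector and
$$V=\bigoplus_{\Delta\in\hf\Z_{\ge0}}V_\Delta,\qquad \dim V_\Delta<\infty,\qquad V_0=\C\vac .$$
The weight $\Delta$ need not determine the parity. Homogeneous elements and graded subspaces are understood with respect to both.

Let $C_2(V)$ be the span of the vectors $a_{(-2)}b$.
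The quotient $R_V=V/C_2(V)$ is a supercommutative algebra with product $a_{(-1)}b$, and $X_V=\Specm R_V$.
We call $V$ {\em lisse} if $\dim R_V<\infty$.
A conical vertex algebra is finitely strongly generated if and only if $R_V$ is finitely generated \cite{Ara12}.

For $V$ conical and $a\in V_\Delta$, set
\begin{align}\label{eq:dagger}
a^\dagger_{(n)}=\sum_{j\ge0}\frac1{j!}(L_1^ja)_{(2\Delta-n-2-j)} .
\end{align}

\begin{Def}
A conical vertex algebra is {\em self-dual} if it has a nondegenerate invariant bilinear form.
Invariance means that $(a_{(n)}u,v)=\epsilon\,(u,a^\dagger_{(n)}v)$ for homogeneous $a,u,v$, where $\epsilon$ is the usual root of unity, depending only on the weight of $a$ and on the parities.
\end{Def}

Distinct weight spaces are orthogonal. If we normalize $(\vac,\vac)=1$, then for homogeneous $u,v$ of the same weight,
\begin{align}\label{eq:form}
(u,v)\vac=\epsilon\,u^\dagger_{(-1)}v .
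\end{align}

Let $V$ be self-dual, and let $\Omega\subset V$ be the orthogonal of $C_2(V)$.
It is the graded dual of $R_V$.
For a graded ideal $I$ of $R_V$, let $I^\perp\subset\Omega$ be its orthogonal; it determines $I$.

\begin{Lem}\label{Lem:selfdual}
\begin{enumerate}
\item $V$ is simple.
\item If $a\in V_\Delta$ and $m\ge2\Delta$, then $a_{(m)}\Omega=0$.
\item $I^\perp$ is the set of $\phi\in\Omega$ such that $a^\dagger_{(-1)}\phi=0$ for all homogeneous $a\in V$ with image in $I$.
\end{enumerate}
\end{Lem}

\begin{proof}
A nonzero ideal is graded, so it contains $\vac$ by \eqref{eq:form}. This gives (1).

By invariance, $\phi$ is orthogonal to $a_{(n)}V$ if and only if $a^\dagger_{(n)}\phi=0$. This gives (3).
It also shows that $a^\dagger_{(n)}\Omega=0$ for $n\le-2$.
Take $n=2\Delta-m-2$ in \eqref{eq:dagger}.
The terms with $j\ge1$ kill $\Omega$ by induction on $\Delta$, since $m-j\ge2(\Delta-j)$.
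The remaining term is $a_{(m)}$, whence (2).
\end{proof}

\section{Free fields and noetherian vertex algebras}\label{sec:noetherian}

Let $(M,\omega)$ be a symplectic vector space, $E$ a vector space with a nondegenerate symmetric form, and $\mathfrak a$ a vector space, all of finite dimension.
We denote by $\beta\gamma(M)$, $\Fer(E)$ and $\SF(\mathfrak a)$ the Fock modules of the following oscillators:
\begin{align*}
[q_r(u),q_s(v)]&=\omega(u,v)\delta_{r+s,0},&& u,v\in M,\ r,s\in\tfrac12+\Z,\\
[\psi_r(e),\psi_s(e')]&=(e,e')\delta_{r+s,0},&& e,e'\in E,\ r,s\in\tfrac12+\Z,\\
[b_m(\xi),c_n(\lambda)]&=\lambda(\xi)\delta_{m+n,0},&& \xi\in\mathfrak a,\ \lambda\in\mathfrak a^*,\ m,n\in\Z\setminus\{0\}.
\end{align*}
Here $q$ is even, $\psi,b,c$ are odd, and the oscillators with positive index kill the vacuum.
These are the $\beta\gamma$ system, the free fermions and the symplectic fermions.
They are generated by the fields $q$ and $\psi$ of weight $\hf$, and $b$ and $\partial c$ of weight $1$.
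All three are conical and self-dual.

\begin{Def}
A vertex algebra is {\em noetherian} if each of its cyclic modules satisfies the ascending chain condition on submodules.
\end{Def}

We use two known results.
\begin{itemize}
\item[(a)] Over an even, lisse, conical vertex algebra with integer weights, every finitely generated module has finite length and is $C_2$-cofinite \cite{ABD,Miy,Hua}.
\item[(b)] If such a vertex algebra is simple, then its fixed point subalgebra under a finite group of weight-preserving automorphisms is lisse \cite[Corollary 7.1]{Rie}.
\end{itemize}

\begin{Pro}\label{Pro:noetherian}
Let a finite group $\Gamma$ act linearly on $\mathfrak a$ and orthogonally on $E$, and set $W=(\Fer(E)\otimes\SF(\mathfrak a))^\Gamma$.
Then $W$ is lisse, and $\beta\gamma(M)\otimes W$ is noetherian.
\end{Pro}

\begin{proof}
Decompose $W=\bigoplus_i W^i$, $i\in(\Z/2)^2$, according to the parity and to $2\Delta$ modulo $2$.
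Then $W^0$ consists of the $\Gamma$-invariants in the tensor product of the even parts of $\Fer(E)$ and $\SF(\mathfrak a)$.
Both even parts are simple and lisse (see \cite{Abe} for the second). So $W^0$ is lisse by (b).

Let $P$ be a $W$-module. For a $W^0$-submodule $P'$, let $W^i\cdot P'$ be the span of the vectors $a_{(n)}v$ with $a\in W^i$, $v\in P'$.
By weak associativity it is a $W^0$-submodule, and $W^i\cdot(W^i\cdot P')=(W^i\cdot W^i)\cdot P'$.
Since $W$ is self-dual, \eqref{eq:form} shows that the ideal $W^i\cdot W^i$ of $W^0$ contains $\vac$ if $W^i\ne0$.
In this case $P'\mapsto W^i\cdot P'$ is an order-preserving involution on the set of $W^0$-submodules of $P$.
By (a), a cyclic module $W\cdot v=\sum_iW^i\cdot(W^0\cdot v)$ therefore has finite length over $W^0$.
Taking $v=\vac$ and using (a) again, we see that $W$ is lisse.

Now let $v$ generate a module over $\beta\gamma(M)\otimes W$, and choose $r_0$ with $q_r(u)v=0$ for all $u$ and $r>r_0$.
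Let $D$ be the Weyl algebra generated by the $q_r(u)$ with $|r|\le r_0$, and $\Phi$ the Fock module of the other $q_r(u)$.
Our module is a quotient of $D\otimes\Phi\otimes(W\cdot v)$.
The latter has a finite filtration with quotients $D\otimes\Phi\otimes P_i$, where $P_i$ is a simple $W^0$-module.
The module $\Phi\otimes P_i$ is simple of countable dimension, so its endomorphisms are scalars.
Hence the submodules of $D\otimes\Phi\otimes P_i$ over $\beta\gamma(M)\otimes W^0$ correspond to the left ideals of $D$.
We conclude because $D$ is noetherian.
\end{proof}

\section{Local models and finite generation}\label{sec:criterion}

\begin{Def}
A {\em local filtration} of a vertex algebra $V$ is a decreasing filtration $(F^kV)_{k\in\hf\Z}$, compatible with the parity, such that $F^0V=V$, $\vac\notin F^{1/2}V$, and
$$(F^iV)_{(n)}F^jV\subset F^{i+j-n-1}V\qquad\text{for all } i,j,n .$$
The vertex algebra $\gr V=\bigoplus_kF^kV/F^{k+1/2}V$ is the corresponding {\em local model} of $V$.
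\end{Def}

We do not require the spaces $F^kV$ to be graded by the weight.
If $F^{1/2}V$ has codimension one, the map $V\to V/F^{1/2}V$ is a character of $R_V$, that is, a point of $X_V$.
The filtration by weight corresponds to the vertex of $X_V$, and its local model is $V$ itself.

The intersection $\bigcap_kF^kV$ is a proper ideal. So by Lemma~\ref{Lem:selfdual}\,(1),
\begin{align}\label{eq:separated}
\textstyle\bigcap_kF^kV=0\qquad\text{if $V$ is self-dual.}
\end{align}

\begin{Th}\label{Th:criterion}
A self-dual conical vertex algebra which has a noetherian local model is finitely strongly generated.
\end{Th}

\begin{proof}
Let the modes of $V$ act on $\Hom_\C(\Omega,V)$ by composition.
The maps $u$ such that, for each $a\in V$, $a_{(n)}u=0$ for large $n$ form a $V$-module, by the commutator formula.
By Lemma~\ref{Lem:selfdual}\,(2), the inclusion $\iota\colon\Omega\to V$ belongs to this module.
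Let $\U$ be the submodule generated by $\iota$.

Let $F^k\U$ be the span of the elements
$$a^1_{(n_1)}\cdots a^s_{(n_s)}\iota,\qquad a^j\in F^{i_j}V,\qquad \textstyle\sum_j(i_j-n_j-1)\ge k .$$
This is an exhaustive decreasing filtration, and $(F^iV)_{(n)}F^k\U\subset F^{i+k-n-1}\U$.
All the terms of the Borcherds identity shift the filtration by the same amount.
Hence $\gr\U$ is a module over $\gr V$, and it is generated by the class of $\iota$.
By hypothesis it satisfies the ascending chain condition.
Moreover, since $\Omega\subset F^0V$,
\begin{align}\label{eq:continuity}
u(\Omega)\subset F^kV\qquad\text{for }u\in F^k\U .
\end{align}

Let $I_1\subset I_2\subset\cdots$ be graded ideals of $R_V$. The spaces
$$\U_l=\{u\in\U\mid u(I_l^\perp)=0\}$$
form an increasing chain of submodules.
For the induced filtrations, we have $\gr\U_l=\gr\U_{l+1}$ for all large $l$. Fix such an $l$.

Let $u\in\U_{l+1}$. Subtracting successively elements of $\U_l$ with the same leading term, we get $u\in\U_l+F^k\U$ for every $k$.
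By \eqref{eq:continuity} and \eqref{eq:separated}, it follows that $u(I_l^\perp)=0$.
This applies to $u=a^\dagger_{(-1)}\iota$ for any homogeneous $a$ with image in $I_{l+1}$, because this element lies in $\U_{l+1}$ by Lemma~\ref{Lem:selfdual}\,(3).
The same lemma then gives $I_l^\perp\subset I_{l+1}^\perp$, so that $I_l=I_{l+1}$.

Thus the ideal of elements of positive weight in $R_V$ is generated by finitely many homogeneous elements.
By induction on the weight, they generate $R_V$ as an algebra.
\end{proof}

\section{BRST reduction}\label{sec:brst}

Let $G$ be a reductive group with Lie algebra $\g$, let $M$ be a symplectic representation with moment map $\mu\colon M\to\g^*$, and let $E$ be an orthogonal representation. Set
$$\V=\beta\gamma(M)\otimes\Fer(E)\otimes\SF(\g),\qquad C=\V^G .$$
We identify $q_{-1/2}(u)$ with the function $\omega(u,\cdot)$ on $M$.
Then $\V=\C[M]\otimes\V^+$, where $\V^+$ is the Fock space of the other creation operators.

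Fix a maximal compact subgroup $G_c$ of $G$, and a basis $(e_a)$ of its Lie algebra which is orthonormal for an invariant inner product.
The structure constants $f_{abd}$ are real and totally antisymmetric.
We write $b_{a,n}$ and $c^a_n$ for the corresponding oscillators, and sum over repeated indices $a,b,d$.
There are currents $J_a$, quadratic in $q$ and $\psi$, such that
$$[J_{a,n},q_r(u)]=q_{n+r}(e_au),\qquad[J_{a,n},\psi_r(e)]=\psi_{n+r}(e_ae).$$
They generate an affine vertex algebra of level $\hf(\tr_E-\tr_M)$.
From now on we assume that the anomaly vanishes:
\begin{align}\label{eq:anomaly}
\tr_M-\tr_E=2\tr_\g .
\end{align}
Then $C$ is the relative BRST complex \cite{FGZ,BLL}. Its differential is
$$Q=\sum_{n\ne0}c^a_{-n}J_{a,n}-\hf\sum_{m,n,m+n\ne0}f_{abd}\,c^a_{-m}c^b_{-n}b_{d,m+n}.$$
On $C$, it is a derivation of square zero which kills the conformal vector.
It raises by one the ghost number $\gh$, which counts the $c$'s minus the $b$'s. We set
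$$H=H(G,M,E)=H^\bullet(C,Q),\qquad \M=\mu^{-1}(0)/\!/G .$$
For $E=0$, condition \eqref{eq:anomaly} is the vanishing of the one-loop beta function, and $H$ is the vertex algebra of the four-dimensional gauge theory \cite{BLL}.
In general $H$ is a boundary vertex algebra in the sense of \cite{CG}.
The variety $\M$ is the {\em Higgs branch}.

\begin{Lem}\label{Lem:H}
The vertex algebra $H$ is conical and self-dual.
\end{Lem}

\begin{proof}
It is conical because $C$ is.
The invariant form of $\V$ is $G$-invariant, so its restriction to $C$ is nondegenerate.
The derivation $Q$ commutes with $L_1$ and kills $\vac$.
Applying it to \eqref{eq:form}, we see that $(Qu,v)=0$ if and only if $(u,Qv)=0$, for homogeneous $u,v$.
Hence the orthogonal of $\ker Q$ in $C$ is the image of $Q$, and the form descends to a nondegenerate form on $H$.
\end{proof}

\section{The classical limit of the BRST complex}\label{sec:hodge}

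Let $\nu$ be the operator on $\V$ which counts the oscillators $q$, $b$ and $c$, but not $\psi$.
Each term of $Q$ changes $\nu$ by $\pm1$. We write accordingly $Q=Q_++Q_-$.

Call $p=L_0+\hf(\gh-\nu)$ the {\em order}. The oscillators $q_{-r}$, $\psi_{-r}$, $b_{-n}$, $c_{-n}$ have orders $r-\hf$, $r$, $n-1$, $n$.
We denote by $\V^{[p]}$ and $C^{[p]}$ the parts of order $p$, and by $C^{[\ge p]}$ the sum of those of order at least $p$.
The operator $Q_+$ preserves the order, and $Q_-$ raises it by one.

The operator $Q_+$ is the classical BRST differential.
Namely, it is the Chevalley--Eilenberg differential of $t\g[t]$ with coefficients in the tensor product of $\Fer(E)$ with the Koszul complex of the map of arc spaces $J_\infty\mu$.
In particular it is defined, and has square zero on $\V$, even without \eqref{eq:anomaly}.
It does not involve $q_{1/2}$, so it is a $\C[M]$-linear endomorphism of $\V^{[p]}$, which is a free $\C[M]$-module of finite rank.

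The next result is due to Beem and Garner \cite{BG}. We include a proof in the form needed here.

\begin{Pro}\label{Pro:hodge}
If $z\in C^{[p]}$ and $Q_+z=0$, then $z+C^{[p+1]}$ contains a $Q$-cocycle.
\end{Pro}

\begin{proof}
The operators
$$\mathsf L=\sum_{n>0}n\,c^a_{-n}c^a_n,\qquad \gh,\qquad \Lambda=\sum_{n>0}\frac1n\,b_{a,-n}b_{a,n}$$
form an $\mathfrak{sl}_2$-triple acting on each weight space of $C$.
The commutator $[\mathsf L,Q]$ is a multiple of $\sum_{m+n+k=0}k\,f_{abd}\,c^a_mc^b_nc^d_k$, which vanishes by symmetrization.
So $Q$ is a highest weight vector of weight one.
Let $\tau\in SL_2$ be the Weyl element with
$$\tau c^a_n\tau^{-1}=b_{a,n}/n,\qquad\tau b_{a,n}\tau^{-1}=-n\,c^a_n .$$
Then $\tau Q\tau^{-1}=\pm[\Lambda,Q]$ on $C$. Since $Q^2=0$, the operators $Q$ and $\tau Q\tau^{-1}$ anticommute on $C$.

Choose a $G_c$-invariant quaternionic structure $j$ on $M$ such that $\omega(ju,jv)=\overline{\omega(u,v)}$ and $\omega(u,ju)>0$ for $u\ne0$.
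Choose also a $G_c$-invariant positive definite real form of $E$.
There is a positive definite Hermitian form on $\V$ for which
\begin{gather*}
q_r(u)^*=\sgn(r)\,q_{-r}(ju),\qquad\psi_r(e)^*=\psi_{-r}(\bar e),\\
(c^a_{-n})^*=\frac{b_{a,n}}{|n|}=\sgn(n)\,\tau c^a_n\tau^{-1},\qquad
(b_{a,n})^*=|n|\,c^a_{-n}=\sgn(n)\,\tau b_{a,-n}\tau^{-1}.
\end{gather*}

For $n\neq0$ write $J_{a,n}=J'_{a,n}+J''_{a,n}$, where $J''_{a,n}$ is the sum of the terms $q_rq_s$ with $rs>0$.
Taking adjoints in the relations which define $J_{a,n}$ gives
$$(J'_{a,n})^*=-J'_{a,-n},\qquad(J''_{a,n})^*=J''_{a,-n}.$$
There are three kinds of terms in $Q$:
$$c^a_{-n}J'_{a,n},\qquad c^a_{-n}J''_{a,n},\qquad c^a_{-m}c^b_{-n}b_{d,m+n}.$$
They change $\nu$ by $\varepsilon=\sgn(n)$, $-\sgn(n)$ and $\sgn(mn(m+n))$, respectively.
For each such term $X$, let $\bar X$ be the term with the opposite mode indices.
The formulas above give $X^*=-\varepsilon\,\tau\bar X\tau^{-1}$; in the third case the minus sign comes from reversing three anticommuting factors. Therefore
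$$Q_+^*=-\tau Q_-\tau^{-1},\qquad Q_-^*=\tau Q_+\tau^{-1}.$$
Taking the part of the anticommutator of $Q$ and $\tau Q\tau^{-1}$ which preserves $\nu$, we obtain
$$Q_+Q_+^*+Q_+^*Q_+=Q_-Q_-^*+Q_-^*Q_-\qquad\text{on } C .$$

Now apply Hodge theory in each weight space.
There is $u\in C^{[p]}$ such that $z+Q_+u$ is killed by the left-hand side.
It is then killed by both $Q_+$ and $Q_-$.
Hence $z-Q_-u=(z+Q_+u)-Qu$ is a $Q$-cocycle.
\end{proof}

\section{The local model at a point of the Higgs branch}\label{sec:local}

Let $x\in\mu^{-1}(0)$ have a closed orbit. Its stabilizer $S$ is reductive; let $\s$ be its Lie algebra.
The subspace $\g x$ of $M$ is isotropic. Choose $S$-stable decompositions
$$\g=\s\oplus\m,\qquad M=\g x\oplus M_x\oplus Y,$$
where $Y$ is isotropic and dual to $\g x$, and $M_x\cong(\g x)^\perp/\g x$ is orthogonal to both. Set
$$A_x=\bigl(\beta\gamma(M_x)\otimes\Fer(E)\otimes\SF(\s)\bigr)^S\subset\V .$$

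\begin{Def}
We say that $x$ is {\em regular} if $S$ acts trivially on $M_x$.
\end{Def}

\begin{Lem}\label{Lem:regular}
If $x$ is regular, then the identity component $S^\circ$ is a torus which acts trivially on $E$.
Consequently $A_x=\beta\gamma(M_x)\otimes W$ with $W$ lisse, and $A_x$ is noetherian.
\end{Lem}

\begin{proof}
The restriction of \eqref{eq:anomaly} to $\s$ reads $\tr_{M_x}-\tr_E=2\tr_\s$, so that $\tr_E+2\tr_\s=0$.
Both forms are negative semidefinite on a compact form of $\s$, hence both vanish.
Thus $\s$ is abelian and acts trivially on $E$.
Apply Proposition~\ref{Pro:noetherian} to $\Gamma=S/S^\circ$.
\end{proof}

Our aim is to show that $A_x$ is a local model of $H$ when $x$ is regular.

Grade $\V$ by the {\em degree} $L_0+\hf\gh=p+\hf\nu$. Every creation operator has positive degree.
Let $t_x$ be the automorphism of the vertex algebra $\V=\C[M]\otimes\V^+$ given by the translation $f\mapsto f(\,\cdot+x)$.
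Let $F^kC$ be the space of $u\in C$ such that $t_xu$ has only components of degree at least $k$.
For such $u$, let $\ini_ku$ be the component of degree $k$ of $t_xu$.
This is a local filtration of $C$, compatible with the order and the ghost number.
The maps $\ini_k$ identify $\gr C$ with a vertex subalgebra of $\V$.

Since $\mu(x)=0$, we have $t_xJ_at_x^{-1}=J_a+q(e_ax)$. It follows that
$$t_xQ_+t_x^{-1}=Q_++\delta,\qquad t_xQ_-t_x^{-1}=Q_-,\qquad
\delta=\sum_{n\ne0}c^a_{-n}\,q_{n+1/2}(e_ax).$$
The operators $Q_\pm$ have degree $\hf$, while $\delta$ preserves both the degree and the order.
Hence $Q$ and $Q_+$ preserve the filtration, and both induce $\delta$ on $\gr C$.

The following lemma uses neither \eqref{eq:anomaly} nor the regularity of $x$.

\begin{Lem}\label{Lem:E1}
The inclusion of $A_x$ in $\V$ induces an isomorphism $A_x\cong H(\gr C,\delta)$.
\end{Lem}

\begin{proof}
Let $I\subset\C[M]$ be the ideal of the smooth closed subvariety $Gx$, and let $P\subset\V^+$ be the part of a given degree.
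An element of $(\C[M]\otimes P)^G$ vanishes to order $j$ at $x$ if and only if it lies in $I^j\otimes P$.
Since $G$ is reductive,
$$(I^j\otimes P)^G/(I^{j+1}\otimes P)^G=(I^j/I^{j+1}\otimes P)^G=\bigl(\operatorname{Sym}^j(M/\g x)^*\otimes P\bigr)^S .$$
So $\gr C$ consists of the $S$-invariants of $\V$ which do not involve the variables $q_{-1/2}(y)$, $y\in Y$.

The derivation $\delta$ is linear in the remaining variables.
For each $n\ge1$, it maps the span of the $b_{-n}(\xi)$, $\xi\in\m$, isomorphically onto that of the $q_{-n+1/2}(u)$, $u\in\g x$.
It also maps the span of the $q_{-n-1/2}(y)$, $y\in Y$, isomorphically onto that of the $c_{-n}(\lambda)$, $\lambda\in\s^\perp$.
The variables which are left over are killed by $\delta$, and they generate $\beta\gamma(M_x)\otimes\Fer(E)\otimes\SF(\s)$.
The lemma follows from the exactness of the Koszul complex.
\end{proof}

In the rest of this section $x$ is regular.

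\begin{Lem}\label{Lem:unobstructed}
If $z\in C$ and $Q_+z\in F^jC$, then $\ini_j(Q_+z)$ is $\delta$-exact in $\gr C$.
\end{Lem}

\begin{proof}
The normalizer $L$ of $S$ in $G$ is reductive \cite{LR}.
We may choose $\m=\lf'\oplus\m''$, with both summands $L$-stable and $\operatorname{Lie}L=\s\oplus\lf'$.
Then $\lf'$ is an ideal of $\operatorname{Lie}L$, and $\m''$ has no nonzero $S$-invariants.
The orbit $Lx=Gx\cap M^S$ is closed in $M^S$.

Let $C'$ be the complex attached to $(L,M^S,E)$, with its differential $Q_+$ and its filtration at $x$.
Define $\rho\colon C\to C'$ by restricting $q$ to $M^S$, and setting to zero the ghosts $b$ and $c$ which correspond to $\m''$.
It preserves the filtrations.
It commutes with $Q_+$, because $\operatorname{Lie}L$ is a subalgebra preserving $M^S$ and $\m''$, and $\mu(M^S)$ vanishes on $\m''$.
As $M_x\subset M^S$, Lemma~\ref{Lem:E1} gives $H(\gr C',\delta)=A_x$, and $\rho$ induces the identity of $A_x$.
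It is therefore enough to prove the statement in $C'$.

By Lemma~\ref{Lem:regular}, $\s$ acts trivially on $M^S$, $E$ and $\operatorname{Lie}L$.
So the ghosts of $\s$ do not occur in the differential of $C'$.
Hence $Q_+$ raises by one the ghost number $\gh'$ of $\lf'$, whereas $H(\gr C',\delta)$ is concentrated in $\gh'=0$.
We may thus assume that $z$ has $\gh'=-1$.
If $z\in F^iC'$ with $i<j$, then $\ini_iz$ is $\delta$-closed, hence exact.
Subtracting a coboundary from $z$, we may then increase $i$.
After finitely many steps $z\in F^jC'$, and $\ini_j(Q_+z)=\delta\ini_jz$.
\end{proof}

\begin{Lem}\label{Lem:classical-lift}
Let $a\in A_x$ have degree $k$ and order $p$.
There is $z\in F^kC^{[p]}$ with $Q_+z=0$ and $\ini_kz=a$.
\end{Lem}

\begin{proof}
Choose $z\in F^kC^{[p]}$ with $\ini_kz=a$. Then $Q_+z\in F^{k+1/2}C$.
By Lemma~\ref{Lem:unobstructed}, after adding to $z$ an element of $F^{k+1/2}C^{[p]}$, we may assume that $Q_+z\in F^jC$ with $j$ as large as we wish.

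Let $I$ be the ideal of $Gx$. The filtration $F$ on $C^{[p]}$ is cofinal with the filtration by the spaces $(I^j\V^{[p]})^G$.
By the Artin--Rees lemma, there is an integer $e$ such that
$$Q_+\V^{[p]}\cap I^{j+e}\V^{[p]}\subset Q_+(I^j\V^{[p]})\qquad\text{for all }j .$$
Projecting onto the $G$-invariants, we find $v\in F^{k+1/2}C^{[p]}$ with $Q_+z=Q_+v$.
Replace $z$ by $z-v$.
\end{proof}

\begin{Lem}\label{Lem:quantum-lift}
Let $a\in A_x$ have degree $k$ and order $p$.
There is $z\in F^kC\cap C^{[\ge p]}$ with $Qz=0$ and $\ini_kz=a$.
\end{Lem}

\begin{proof}
We argue by induction on $k-p\in\hf\Z_{\ge0}$.
By Lemma~\ref{Lem:classical-lift} and Proposition~\ref{Pro:hodge}, there is a $Q$-cocycle $z_0+w$ with $z_0\in F^kC^{[p]}$, $\ini_kz_0=a$ and $w\in C^{[\ge p+1]}$.

Suppose that $w\in F^jC$ with $j\le k$.
Since $\delta$ preserves the order, $\ini_jw$ is $\delta$-closed.
By Lemma~\ref{Lem:E1}, $\ini_jw=a'+\delta\ini_jv$, where $a'\in A_x$ and $v\in F^jC$ have only components of order at least $p+1$.
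The induction hypothesis applies to the components of $a'$.
Subtracting their lifts and $Qv$ from $w$, we obtain $w\in F^{j+1/2}C\cap C^{[\ge p+1]}$, and $z_0+w$ is still a cocycle.
After finitely many steps $w\in F^{k+1/2}C$, as required.
\end{proof}

We recall a standard fact about filtered complexes.

\begin{Lem}\label{Lem:degenerate}
Let $(K,d)$ be a complex with a decreasing filtration indexed by $\hf\Z_{\ge0}$, with $F^0K=K$.
If every homogeneous class in $H(\gr K)$ is represented by the leading term of a cocycle, then $\gr H(K)\cong H(\gr K)$ for the induced filtration.
\end{Lem}

\begin{proof}
Suppose that $du\in F^kK$ and $u\in F^jK$ with $j<k$.
The leading term of $u$ is closed. Subtracting a cocycle from $u$, we may therefore increase $j$, and finally assume that $u\in F^kK$.
So taking leading terms gives a well-defined map $F^kH(K)\to H(\gr^kK)$.
It is surjective by hypothesis, and its kernel is $F^{k+1/2}H(K)$.
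\end{proof}

Lemmas~\ref{Lem:E1}, \ref{Lem:quantum-lift} and \ref{Lem:degenerate} now give the following result.

\begin{Th}\label{Th:local-model}
If $x$ is regular, the filtration induced on $H$ is a local filtration, and $\gr H\cong A_x$ as vertex algebras.
\end{Th}

\section{Applications to gauge theories}\label{sec:applications}

\begin{Th}\label{Th:main}
Assume \eqref{eq:anomaly}, and that $\mu^{-1}(0)$ has a regular point.
Then $H(G,M,E)$ is a simple, finitely strongly generated vertex algebra.
\end{Th}

\begin{proof}
By Lemma~\ref{Lem:H}, $H$ is conical and self-dual, hence simple.
By Theorem~\ref{Th:local-model} and Lemma~\ref{Lem:regular}, it has a noetherian local model.
Apply Theorem~\ref{Th:criterion}.
\end{proof}

\begin{Co}\label{Co:higgsable}
Assume \eqref{eq:anomaly}, and that $\mu^{-1}(0)$ contains a closed orbit with finite stabilizer.
Then $H(G,M,E)$ is finitely strongly generated, and
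$$H^i(C,Q)=H^i(C,Q_+)=0\qquad\text{for }i\ne0 .$$
In particular, the higher Koszul homology of $\mu$ has no nonzero $G$-invariants.
\end{Co}

\begin{proof}
Let $x$ lie on this orbit. Then $\mu^{-1}(0)$ is smooth at $x$.
By the slice theorem \cite{Lun}, it is \'etale locally isomorphic to $G\times_SM_x$ near $Gx$.
A general point of the slice has a closed orbit, and its stabilizer is the kernel of the action of $S$ on $M_x$.
So we may assume that $x$ is regular, and Theorem~\ref{Th:main} applies.

As $\s=0$, the algebra $\gr H=A_x$ has ghost number zero. By \eqref{eq:separated}, so does $H$.
The filtration by the spaces $C^{[\ge p]}$ is finite in each weight.
Applying Proposition~\ref{Pro:hodge} and Lemma~\ref{Lem:degenerate} to it, we get the statement for $Q_+$.
Finally, $(C^{[0]},Q_+)$ is the invariant part of the Koszul complex of $\mu$.
\end{proof}

For example, the corollary applies to any quiver gauge theory whose affine Nakajima variety has a nonempty regular locus, and to any $E$ which cancels its anomaly.

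We turn to four-dimensional theories with full hypermultiplets.
The following lemma is in the spirit of \cite{AVE}.

\begin{Lem}\label{Lem:invariants}
Let $N\ne0$ be a representation of a connected semisimple group $G$ such that $\tr_N=\tr_\g$. Then $\C[N]^G\ne\C$.
\end{Lem}

\begin{proof}
Suppose that $\C[N]^G=\C$. Since $G$ has no nontrivial characters, there are no nonconstant rational invariants either.
Hence there is an open orbit $Gv$, and it is stable under scalars.
So the stabilizer of the line $\C v$ has a cocharacter which acts nontrivially on $v$.
Thus there is $h\in\g$, acting semisimply with rational eigenvalues, such that $hv=v$.

The map $\g\to N$, $\xi\mapsto\xi v$, is surjective and raises the eigenvalues of $h$ by one.
Let $w_1,\dots,w_n$ be the eigenvalues of $h$ on $N$.
Then $w_1-1,\dots,w_n-1$ occur, with their multiplicities, among the eigenvalues of $h$ on $\g$.
As $\sum w_i=0$, we obtain
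$$\tr_\g(h,h)\ge\textstyle\sum_i(w_i-1)^2=\tr_N(h,h)+n,$$
which is a contradiction.
\end{proof}

\begin{Th}\label{Th:4d}
Let $N$ be a representation of a reductive group $G$ such that $\tr_N=\tr_\g$, and let $M=N\oplus N^*$.
Then $N\subset\mu^{-1}(0)$ contains a regular point.
Hence the vertex algebra $H(G,M,0)$ is finitely strongly generated.
\end{Th}

\begin{proof}
Let $Gx\subset N$ be a closed orbit of principal isotropy type \cite{Lun,LR}.
The representation $N/\g x$ of its stabilizer $S$ is the sum of a trivial representation and of a representation $N'$ with $\C[N']^S=\C$.
Since $S/S^\circ$ is finite, we also have $\C[N']^{S^\circ}=\C$.

On $\s$ we have $\tr_{N'}=\tr_N-\tr_{\g/\s}=\tr_\s$.
In particular the connected center of $S^\circ$ acts trivially on $N'$.
Applying Lemma~\ref{Lem:invariants} to the derived group of $S^\circ$, we get $N'=0$.
So $S$ acts trivially on $M_x\cong(N/\g x)\oplus(N/\g x)^*$, and Theorem~\ref{Th:main} applies.
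\end{proof}

\section{Associated varieties and Higgs branches}\label{sec:variety}

We keep the hypotheses of Theorem~\ref{Th:4d}, so that $X_H$ is an affine variety of finite type.

Let $\pi\colon C\to\C[\mu^{-1}(0)]^G$ be the map which sets to zero all the oscillators other than the $q_{-1/2}(u)$, and then restricts to $\mu^{-1}(0)$.
By Wick's formula,
\begin{align}\label{eq:wick}
(C^{[\ge p]})_{(n)}C^{[\ge p']}\subset C^{[\ge p+p'-n-1]},
\end{align}
and $a_{(-1)}u\equiv au$ modulo $C^{[\ge p+1]}$ for $a\in C^{[0]}$, $u\in C^{[p]}$.
Since $\pi$ kills the coboundaries, it induces an algebra homomorphism $R_H\to\C[\mu^{-1}(0)]^G$.
This homomorphism is surjective by Proposition~\ref{Pro:hodge}.
Thus $\M$ is a closed subvariety of $X_H$, as in \cite{BR}.

Let $x\in N$ be a regular point, and let $\bar x$ be its image in $\M$.

\begin{Th}\label{Th:component}
The varieties $\M$ and $X_H$ both have dimension $\dim M_x$ at $\bar x$.
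In particular, some irreducible component of $\M$ is an irreducible component of $X_H$.
If $X_H$ is irreducible, then $X_H=\M$.
\end{Th}

To prove this, we compare the local filtration with the adic one.
We use one more grading on $\V$, which we call the {\em height}.
The oscillator $q_{-r}(u)$ has height $r-\hf$ if $u\in N^*$, and $r+\hf$ if $u\in N$. The ghosts $b_{-n}$ and $c_{-n}$ have height $n$.
The height is preserved by $Q_\pm$ and $t_x$, and it is additive for the product $a_{(-1)}b$.
Let $C_d$ be the part of $C$ of height $d$.
Then $C_0=\C[N]^G$ consists of $Q$-cocycles, and $C_d$ is a finitely generated $C_0$-module whose elements have order at most $d$.
Let $\bb\subset C_0$ be the maximal ideal of $x$.

\begin{Lem}\label{Lem:adic}
For all $d$ and $s$, there is $k$ such that every $Q$-cocycle in $F^kC_d$ is a sum of elements $g_{(-1)}z'$, with $g\in\bb^s$ and $z'\in C_d$ a $Q$-cocycle.
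\end{Lem}

\begin{proof}
Let $I\subset\C[N]$ be the ideal of $Gx$, and $P$ a finite-dimensional $G$-module.
By Hilbert's theorem, $\bigoplus_j(I^j\otimes P)^G$ is a finitely generated module over the finitely generated algebra $\bigoplus_j(I^j)^G$.
The generators of this algebra with $j>0$ lie in $\bb$.
It follows that, for any $s'$, we have $F^kC_d\subset\bb^{s'}C_d$ for large $k$.
By the Artin--Rees lemma, we then also have, for large $k$,
\begin{align}\label{eq:AR}
F^kC_d^{[p]}\cap\ker Q_+\subset\bb^{s'}\bigl(C_d^{[p]}\cap\ker Q_+\bigr).
\end{align}

We prove the lemma for cocycles in $C_d^{[\ge p]}$ by descending induction on $p$. It is trivial for $p>d$.
Suppose that $k_1$ works for $p+1$.
Take $s'\ge\max(s,2k_1)$, and $k\ge k_1$ satisfying \eqref{eq:AR}.
Let $z\in F^kC_d^{[\ge p]}$ be a $Q$-cocycle.
Its component of order $p$ is killed by $Q_+$, so it equals $\sum_i g_iz_i$ with $g_i\in\bb^{s'}$ and $z_i\in C_d^{[p]}\cap\ker Q_+$.
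By Proposition~\ref{Pro:hodge}, there are $Q$-cocycles $z_i'\in z_i+C_d^{[p+1]}$.
Since $g_i\in F^{s'/2}C$, the cocycle $z-\sum_i(g_i)_{(-1)}z'_i$ lies in $F^{k_1}C_d^{[\ge p+1]}$.
The induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:component}]
Write $R=R_H$, and let $F^kR$ be the image of $F^kH$.
Then $\n=F^{1/2}R$ is the maximal ideal of $\bar x$.
By Theorem~\ref{Th:local-model}, $\gr R$ is a quotient of $R_{A_x}=\C[M_x]\otimes R_W$, and $R_W$ is finite-dimensional by Lemma~\ref{Lem:regular}.
So $\gr R$ is generated in degrees at most some $k_0$.
It follows that
$$F^{sk_0}R\subset\n^s+F^kR\qquad\text{for all }s\text{ and }k .$$
All these spaces are graded by the height.
In a given height, $F^kR\subset\n^s$ for large $k$, by Lemma~\ref{Lem:adic}.
Hence $F^{sk_0}R\subset\n^s$, and
$$\dim R/\n^s\le\dim R/F^{sk_0}R=O(s^{\dim M_x}).$$
Thus $X_H$ has dimension at most $\dim M_x$ at $\bar x$.

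On the other hand, $B=\C[\mu^{-1}(0)]^G$ is the cohomology of $(C^{[0]},Q_+)$ in ghost number zero.
By Lemmas~\ref{Lem:classical-lift} and \ref{Lem:degenerate}, $\gr B\cong\C[M_x]$.
The $s$-th power of the maximal ideal of $\bar x$ in $B$ is contained in $F^{s/2}B$.
So its codimension is at least the dimension of the space of polynomials of degree less than $s$ on $M_x$.
Thus $\M$ has dimension at least $\dim M_x$ at $\bar x$.
Since $\M$ is closed in $X_H$, all the assertions follow.
\end{proof}

\end{document}
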